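\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newtheorem{notations}[theorem]{Notations}

\newcommand{\oM}{\overline{\mathrm M}}
\newcommand{\bP}{\mathbb P}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\cT}{\mathcal T}
\newcommand{\wP}{\widetilde P}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Spec}{\operatorname{Spec}}

\title{A global Mn\"ev theorem for stable hyperplane arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix any dimension $d\ge22$. We prove that every integral projective scheme
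over $\bZ$ is the image of an entire connected component of a moduli space of
$d$-dimensional stable hyperplane arrangements, under a morphism with a
rational section.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction and main results}

The moduli space of $n$ general hyperplanes in $\bP^{r-1}$ is an open subset
of the following projective schemes over $\bZ$, which carry families of stable
pairs:
\begin{enumerate}
\item the space $\oM(r,n)$ of Hacking, Keel and Tevelev \cite{HKT}, which
goes back to \cite{Kapranov,Lafforgue}, and
\item Alexeev's spaces $\oM_\beta(r,n)$ \cite{Alexeev}, one for each rational
weight $\beta=(b_1,\dots,b_n)$ with $0<b_i\le1$ and $\sum b_i>r$. The weight
$(1,\dots,1)$ gives $\oM(r,n)$.
\end{enumerate}

For $r=2$ these are the smooth irreducible spaces of weighted pointed rational
curves. For $r\ge3$ they can be reducible \cite{HKT}. Moreover, Mn\"ev's
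theorem \cite{Mnev} shows that their \emph{strata} are as complicated as
arbitrary schemes \cite{Lafforgue,KT}; compare \cite{Vakil} and
\cite[Question 2.10]{Alexeev}.

This says nothing about deformation classes. The incidences of a special
arrangement can be destroyed by moving the hyperplanes, and the arrangement is
thereby joined to the main component, which is a rational variety. We show that
incidences can be made indestructible by adding hyperplanes. Universality then
holds for connected components, in a fixed dimension and over $\bZ$.

\begin{theorem}[Global universality]\label{thm:main}
Let $r\ge23$, and let $Z$ be an integral projective scheme over $\bZ$, not
necessarily flat. There is an integer $n_0$ such that, for every weight $\beta$
with at least $n_0$ entries equal to $1$, the scheme $\oM_\beta(r,n)$ has a
connected component $W$ with a morphism $W\to Z$ which admits a section over a
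dense open subset of $Z$.

In particular, this holds for $\oM(r,n)$ for all $n\ge n_0$.
\end{theorem}

\begin{corollary}\label{cor:main}
Fix $r\ge23$. Each of the following holds for all sufficiently large $n$.
\begin{enumerate}
\item (Characteristic) Given a prime $p$, there is a connected component of
$\oM(r,n)$ on which $p=0$. None of its points lifts modulo $p^2$.
\item (Galois action) Given a number field $K$, the Galois set of connected
components of $\oM(r,n)_{\overline\bQ}$ has an orbit isomorphic to
$\operatorname{Hom}(K,\overline\bQ)$.
\item (Topology) Given a smooth connected complex projective variety $X$
defined over $\overline\bQ$, there is a connected component $W$ of
$\oM(r,n)_\bC$ such that $\pi_1(X)$ is a retract of $\pi_1(W)$ and
$H^*(X,\bZ)$ is a direct summand of $H^*(W,\bZ)$.
\end{enumerate}
\end{corollary}

The closest earlier results are the disconnected toric Hilbert schemes of
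Santos \cite{Santos00,Santos05} and Liu's theorem that the flip graph of
$\Delta^4\times\Delta^N$ is disconnected for large $N$ \cite{Liu}; see also
\cite{MRG}. From Santos we borrow the idea of a locally acyclic orientation in
which no edge can be reversed. In the toric setting every connected component
contains a monomial ideal, which is defined over $\bZ$, so the phenomena (1)
and (2) do not occur there.

We do not describe the fibers of $W\to Z$, and we do not claim that the bound
$r\ge23$ is optimal.

\begin{notations}
A \emph{configuration} over a field $k$ is a list $v=(v_1,\dots,v_n)$ of
vectors spanning $k^r$, the equations of the hyperplanes. The indices are
called \emph{labels}. The hypersimplex $\Delta(r,n)$ is the convex hull of the
indicator vectors of the $r$-sets of labels. The matroid polytope $P(v)$ is the
convex hull of those corresponding to bases. The cone over a polytope $P$ is
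$\wP$. The point $(f':f'')\in\bP^1$ has the value $f'/f''$.
\end{notations}

Here is the plan of the proof. Cross-ratios define morphisms
$\oM(r,n)\to\bP^1$. We find a finite set of them such that, near their common
zeros, each is a unit times a product of two members of the set. By Nakayama's
lemma the zero scheme is open and closed (Section~\ref{sec:locks}). The main
difficulty is to show that it is nonempty, since it cannot contain a limit of
general arrangements. We first degenerate to a reducible pair. Then we
degenerate its components separately, at rates which agree on overlaps but are
globally inconsistent (Section~\ref{sec:point}). Von Staudt's constructions
supply the equations of $Z$ (Section~\ref{sec:plane}).

\section{Review of the moduli space, and a gluing lemma}

Let $S$ be the ring generated over $\bZ$ by the maximal minors
$[i_1\dots i_r]$ of a generic $r\times n$ matrix. It is graded by $\bZ^n$. Let
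$\Gamma$ be the set of degrees $d$ with $S_d\ne0$.

\begin{definition}[\cite{HKT}, {\cite[\S4]{Alexeev}}]
An $A$-point of $\oM(r,n)$ is a graded quotient ring $R$ of $S\otimes A$ such
that $R_d$ is locally free of rank one for all $d\in\Gamma$.
\end{definition}

This functor is represented by a projective scheme \cite{HS}. We use two
standard facts.
\begin{enumerate}
\item[(F1)] For a configuration $v$ and $d\in\Gamma$, the evaluation
$\ev_v\colon S_d\to k$ is nonzero iff $d\in\wP(v)$ \cite{White}.
\item[(F2)] For a geometric point $R$, the full-dimensional polytopes $P(v)$ of
the configurations $v\in\Spec R$ cover $\Delta(r,n)$ \cite[\S4]{Alexeev}.
\end{enumerate}

A $k$-point $w$ is the same as a collection of nonzero linear forms
$w_d\colon S_d\otimes k\to k$, $d\in\Gamma$, each given up to a scalar, such
that
\begin{equation}\label{eq:mult}
w_{d+d'}(fg)=c_{d,d'}\,w_d(f)\,w_{d'}(g)\qquad(f\in S_d,\ g\in S_{d'})
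\end{equation}
for some $c_{d,d'}\in k$, possibly zero.

Keeping only the degrees over a face of $\Delta(r,n)$ gives the \emph{deletion}
morphisms $\oM(r,n)\to\oM(r,n_0)$ for $n_0\le n$. In the same way, the minors
containing a fixed set $C$ of labels give the \emph{contraction} morphism
$\oM(r,n)\to\oM(r-|C|,n-|C|)$.

For a lattice $\Lambda$ of Laurent monomials, let $k(\Lambda)$ be the fraction
field of $k[\Lambda]$. A total group order on $\Lambda$ defines a valuation of
$k(\Lambda)$ with residue field $k$. The positive monomials lie in its maximal
ideal.

\begin{lemma}[Gluing]\label{lem:glue}
Let $k$ be infinite. Suppose that $\Delta(r,n)$ is covered by polytopes $P$,
each equipped with a totally ordered saturated sublattice
$\Lambda_P\subset\Lambda$ and a configuration $v^P$ over $k(\Lambda_P)$ with
$P(v^P)=P$. Assume that for all $P,Q$:
\begin{enumerate}
\item for $d\in\Gamma\cap\wP\cap\widetilde Q$, the forms $\ev_{v^P}$ and
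$\ev_{v^Q}$ on $S_d$ are proportional over $k(\Lambda)$;
\item the two orders agree on $\Lambda_P\cap\Lambda_Q$.
\end{enumerate}
Then there is a point $w\in\oM(r,n)(k)$ such that, for $d\in\Gamma\cap\wP$, the
form $w_d$ is the specialization of $\ev_{v^P}$, as a point of projective
space, at the valuation of $k(\Lambda_P)$.
\end{lemma}

\begin{proof}
The field $k(\Lambda_P)$ consists of the functions in $k(\Lambda)$ invariant
under the subtorus annihilating $\Lambda_P$. Hence
$k(\Lambda_P)\cap k(\Lambda_Q)=k(\Lambda_P\cap\Lambda_Q)$. The projective point
in (1) is defined over this field, on which the two valuations agree by (2). So
$w_d$ is well defined.

To check \eqref{eq:mult}, choose $P$ with $d+d'\in\wP$. If one of $d,d'$ is not
in $\wP$, then $\ev_{v^P}$ vanishes on $S_dS_{d'}$. So does its specialization,
and we take $c_{d,d'}=0$. Otherwise, scale $\ev_{v^P}$ in the degrees
$d,d',d+d'$ to be integral with nonzero reduction. The scaled forms satisfy
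\eqref{eq:mult}. The constant is integral, as one sees by choosing $f,g$ with
unit values. Now reduce.
\end{proof}

\section{Cross-ratios}

Let $C$ be a set of $r-2$ labels and let $x,y,a,b$ be four other labels. The
two monomials in
\[
\langle x,y;a,b\rangle_C=\big([Cxa][Cyb]:[Cya][Cxb]\big)
\]
span their graded piece of $S$, by the three-term Pl\"ucker relation. So they
define a morphism $\oM(r,n)\to\bP^1$, a \emph{cross-ratio}. By the same
relation, permutations of $x,y,a,b$ act on it by the usual fractional linear
transformations.

For morphisms $f,g,h$ to $\bP^1$, we write $fg=h$ if $f'g'h''=f''g''h'$. Near a
point where $f$ and $g$ are finite, this says that $h$ is finite and equals
their product.

\begin{lemma}\label{lem:id}
For distinct labels outside $C$, one has on $\oM(r,n)$:
\begin{enumerate}
\item $\langle x,y;a,b\rangle_C\,\langle y,z;a,b\rangle_C
=\langle x,z;a,b\rangle_C$, where $|C|=r-2$;
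\item $\langle x,y;a,b\rangle_{Cc}\,\langle x,y;b,c\rangle_{Ca}
=\langle x,y;a,c\rangle_{Cb}$, where $|C|=r-3$.
\end{enumerate}
\end{lemma}

\begin{proof}
We omit $C$ from the brackets. For (1), put
\[
M_x=[xa][yb][zb],\quad M_y=[xb][ya][zb],\quad M_z=[xb][yb][za].
\]
There are three other monomials of this degree $d$, and by the Pl\"ucker
relations they are differences of these. So $M_x,M_y,M_z$ generate $R_d$. The
three cross-ratios $f,g,h$ satisfy
\[
f''M_x=f'M_y,\qquad g''M_y=g'M_z,\qquad h''M_x=h'M_z.
\]
The determinant of this system annihilates $R_d$, so it is zero. This is (1).
The proof of (2) is the same, using the monomials
\begin{equation}\label{eq:N}
[xbc][ayc][aby],\qquad [ybc][axc][aby],\qquad [ybc][ayc][abx].
\end{equation}
They span their graded piece for the same reason: taking complements in the
five labels turns this case into the previous one.
\end{proof}

A \emph{frame} is a set $I$ of $r+1$ labels. For distinct $i,j,l\in I$ and
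distinct $x,y\notin I$, put
\[
x(ij|l)=\langle x,i;l,j\rangle_{I\setminus\{i,j,l\}},\qquad
\tfrac xy(ij|l)=\langle x,y;l,j\rangle_{I\setminus\{i,j,l\}}.
\]
These are easy to compute on a configuration in which the vectors of $I$ span.
Let $\sum_{h\in I}\alpha_hv_h=0$ be their relation, and write
$v_x=\sum_{h\in I}\gamma_hv_h$. If $\alpha_i\alpha_j\alpha_l\ne0$, then, up to
a common nonzero factor of the numerator and the denominator,
\begin{equation}\label{eq:coord}
x(ij|l)=(x_i-x_j:x_i-x_l),\qquad\text{where }x_h=\gamma_h/\alpha_h.
\end{equation}
For a fixed argument $(ij|l)$, Lemma~\ref{lem:id}(1) reads
\begin{equation}\label{eq:chain}
\tfrac xy\cdot y=x,\qquad \tfrac xy\cdot\tfrac yz=\tfrac xz.
\end{equation}

\begin{lemma}\label{lem:unit}
Let $i,j,l,h\in I$ be distinct. Near a point where $x(lh|i)$ and $y(lh|i)$
vanish, the cross-ratios $\frac xy(ij|l)$ and $\frac xy(ij|h)$ differ by a unit
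factor.
\end{lemma}

\begin{proof}
The functions $x(ih|l)=1-x(lh|i)$ and $y(ih|l)=1-y(lh|i)$ are units. By
\eqref{eq:chain}, so is $\frac xy(ih|l)$. By Lemma~\ref{lem:id}(2),
$\frac xy(ij|h)\cdot\frac xy(ih|l)=\frac xy(ij|l)$.
\end{proof}

\section{Open and closed conditions}\label{sec:locks}

\begin{definition}
A \emph{separation} $(I,x,A,B)$ consists of a frame $I$, a label $x\notin I$,
and disjoint subsets $A,B\subset I$. Its \emph{sides} are $(x,A,B)$ and
$(x,B,A)$. The cross-ratios of a side $(x,D,E)$ are the $x(ij|l)$ with
$i\ne j$ in $D$ and $l\in E$.

A configuration \emph{satisfies} the separation if each cross-ratio of both
sides has zero numerator and nonzero denominator on it. In the coordinates
\eqref{eq:coord}, $x$ takes one value on $A$ and a different value on $B$.
\end{definition}

\begin{theorem}[Locking]\label{thm:lock}
Let $r\ge23$. Let $v=(v_1,\dots,v_m)$ be a configuration over a field $k$ which
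satisfies a finite list of separations with $|A|=|B|=3$. Then there are an
integer $n_0\ge m$ and an open and closed subscheme $W_0\subset\oM(r,n_0)$ such
that:
\begin{enumerate}
\item The cross-ratios of these separations vanish identically on $W_0$.
\item For each $n\ge n_0$, there are a finitely generated purely transcendental
extension $k'/k$ and a point $w\in\oM(r,n)(k')$ lying over $W_0$, with
$w_d=\ev_v$ for all degrees $d\in\wP(v)$.
\end{enumerate}
\end{theorem}

In this section we construct $W_0$. Part (2) is proved in the next one.

Consider the Paley tournament on $\bZ/7$: there is an arrow $u\to u'$ when
$u'-u\in\{1,2,4\}$. Let $\cT$ be the set of $21$ \emph{triangles}
\[
\{u,\ u+d,\ u+2d\},\qquad u\in\bZ/7,\quad d\in\{1,2,4\}.
\]
Doubling permutes the set $\{1,2,4\}$. This has two consequences.
\begin{enumerate}
\item[(T1)] The arrows order each triangle linearly.
\item[(T2)] Each arrow $u\to u''$ is the long side of a triangle
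$u\to u'\to u''$.
\end{enumerate}
For $u\in\{1,2,4\}$ we put $\tau_u=\{0,u,2u\}$. This triangle contains the
arrow $u\to2u$.

\begin{definition}
A \emph{lock} $g$ for one of the given separations, with frame $I$, consists of
a $3$-set $A_g\subset I$ and an injection
$\iota_g\colon\cT\to I\setminus A_g$. For $u\in\bZ/7$, put
$B_{g,u}=\{\iota_g\tau\mid u\in\tau\}$.
\end{definition}

For every lock $g$ of every given separation, add seven new labels $y_{g,u}$,
$u\in\bZ/7$, and seven new separations $(I,y_{g,u},A_g,B_{g,u})$. Let $n_0$ be
the total number of labels.

The sides $(y_{g,u},A_g,B_{g,u})$ are called \emph{shallow}. All other sides of
the given and the new separations are called \emph{deep}. A deep side $(x,D,E)$
has $|E|=3$. We say that a lock $g$ with the same frame \emph{fits} this side
at a pair $i\ne j$ in $D$ if
\[
i,j\in A_g\qquad\text{and}\qquad\iota_g\{\tau_1,\tau_2,\tau_4\}=E.
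\]
Such a lock always exists, because $|I|\ge24=3+21$. The label $x$ is not one of
its seven labels, because $E\ne A_g$.

Let $\Phi$ be the following set of cross-ratios:
\begin{enumerate}
\item[(a)] those of all sides, shallow and deep;
\item[(b)] $\dfrac{y_{g,u}}{y_{g,u'}}(ij|\iota_g\tau)$, where $i\ne j$ lie in
$A_g$ and $u\to u'$ is an arrow of $\tau\in\cT$;
\item[(c)] $\dfrac{x}{y_{g,u}}(ij|\iota_g\tau)$, where $g$ fits a deep side
$(x,D,E)$ at $i,j$, and $0\ne u\in\tau\in\{\tau_1,\tau_2,\tau_4\}$.
\end{enumerate}
Let $W_0\subset\oM(r,n_0)$ be their common zero scheme. It is closed and
satisfies \ref{thm:lock}(1).

\begin{lemma}\label{lem:open}
$W_0$ is an open subscheme of $\oM(r,n_0)$.
\end{lemma}

\begin{proof}
Work in the local ring of $\oM(r,n_0)$ at a point of $W_0$, and let
$\mathfrak a$ be the ideal generated by $\Phi$. By Nakayama's lemma it suffices
to show that $\Phi\subset\mathfrak a^2$. We drop $g$ from the notation and
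write $\tau$ for $\iota_g\tau$. In both uses of Lemma~\ref{lem:unit} below, its
hypothesis is the vanishing of cross-ratios of type (a).

\emph{Type (b).} Let $u\to u''$ be an arrow of $\tau$, and let
$\tau'=\{u,u',u''\}$ be given by (T2). By Lemma~\ref{lem:unit} and
\eqref{eq:chain}, $\frac{y_u}{y_{u''}}(ij|\tau)$ is a unit times
\[
\frac{y_u}{y_{u''}}(ij|\tau')
=\frac{y_u}{y_{u'}}(ij|\tau')\cdot\frac{y_{u'}}{y_{u''}}(ij|\tau').
\]

\emph{Type (c).} Write $u=2u'$ with $u'\in\{1,2,4\}$. Both $\tau$ and
$\tau_{u'}$ lie in $E\cap B_u$. So $\frac x{y_u}(ij|\tau)$ is a unit times
\[
\frac x{y_u}(ij|\tau_{u'})
=\frac x{y_{u'}}(ij|\tau_{u'})\cdot\frac{y_{u'}}{y_u}(ij|\tau_{u'}).
\]

\emph{Type (a), deep side.} Given $x(ij|l)$, choose a lock which fits at $i,j$.
Then $l=\tau_u$ for some $u\in\{1,2,4\}$, and
$x(ij|l)=\frac x{y_u}(ij|l)\cdot y_u(ij|l)$.

\emph{Type (a), shallow side.} Given $y_u(ij|l)$, choose a triangle $\tau$
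containing an arrow $u\to u'$. Then
$y_u(ij|\tau)=\frac{y_u}{y_{u'}}(ij|\tau)\cdot y_{u'}(ij|\tau)$ lies in
$\mathfrak a^2$. If $l\ne\tau$, Lemma~\ref{lem:id}(2) gives
$y_u(ij|l)=y_u(ij|\tau)\cdot\big(1-y_u(l\tau|i)\big)$.
\end{proof}

\section{Construction of a locked arrangement}\label{sec:point}

We now prove Theorem~\ref{thm:lock}(2).

\subsection*{A family of general arrangements}
Replace each $v_i$ by $v_i+t^2v_i'$, where the entries of the $v_i'$ are new
indeterminates. To each label beyond $n_0$ assign a vector of new
indeterminates. Call all these the \emph{old} vectors. They are in general
position over $F=\bigcup_N k_1((t^{1/N}))$, where $k_1$ is a purely
transcendental extension of $k$.

For a lock $g$ with frame $I$, let $e_i\in F^r$, $i\in I$, be nonzero multiples
of the old vectors such that $\sum e_i=0$. To the label $y=y_{g,u}$ assign the
vector
\begin{equation}\label{eq:y}
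\sum_{i\in B_{g,u}}e_i
+t\,s_{g,u}\sum_{i\in A_g}c_{y,i}\,e_i
+t^2\sum_{i\in B_{g,u}}c_{y,i}\,e_i
+t^{-1}\!\!\sum_{i\in I\setminus(A_g\cup B_{g,u})}\!\!\xi_{y,i}\,e_i,
\end{equation}
where all $c_{y,i}$, $\xi_{y,i}$, $s_{g,u}$ are independent indeterminates. The
\emph{terms} of $y$ are the first sum, taken as a whole, and the individual
summands of the other three sums.

Put $k'=k_1(c)$. Let $\Lambda$ be the lattice of monomials in the variables
$\xi$ and $s$, and let $K=k'(\Lambda)$. Each vector \eqref{eq:y} is generic
with respect to the others. So we have a configuration of $n$ vectors in
general position over the Puiseux series with coefficients in $K$.

By \eqref{eq:coord}, the cross-ratios of shallow sides have order exactly $1$
in $t$. Those of deep sides have order at least $2$. Therefore, as $t\to0$:
\begin{enumerate}
\item[(L1)] the cross-ratios of types (a) and (c) tend to $0$;
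\item[(L2)] a cross-ratio of type (b) tends to $s_{g,u}/s_{g,u'}$ times a
nonzero element of $k'$.
\end{enumerate}

\subsection*{The first limit}
This step is the usual one, as in \cite{Kapranov}. The orders in $t$ of the
minors define a regular subdivision of $\Delta(r,n)$. Let $P$ be a maximal
cell. Rescale the vectors by rational powers of $t$ so that all minors are
integral, and the unit minors are those at the vertices of $P$. The rescaled
vectors generate a lattice $L$ over the valuation ring. By Cramer's rule, each
vertex of $P$ gives a basis of $L$.

Reducing the vectors in $L$ gives a configuration $v^P$ over $K$ with polytope
$P$. For $d\in\Gamma\cap\wP$, the form $\ev_{v^P}$ on $S_d$ is nonzero by (F1).
It is therefore the limit at $t=0$ of the evaluation on our family. In
particular, condition (1) of Lemma~\ref{lem:glue} holds.

The next lemma is the key point. It says that a single cell can compare the
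parameters $s_{g,u}$ only within one triangle.

\begin{lemma}\label{lem:local}
For each maximal cell $P$ one can choose a triangle $\tau_g\in\cT$ for every
lock $g$, with the following property. After a change of basis and a rescaling
of its vectors, $v^P$ is defined over $k'(\Lambda_P)$, where $\Lambda_P$ is
generated by
\begin{enumerate}
\item $s_{g,u}$ and the $\xi_{y,i}$, for $y=y_{g,u}$ with $u\in\tau_g$, and
\item the ratios $\xi_{y,i}/s_{g,u}$, for $y=y_{g,u}$ with $u\notin\tau_g$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that $L$ contains every term of each rescaled vector $y$. Write
this vector as $\sum_j\gamma_jf_j$, one summand for each term. Here
$f_j\in F^r$, and the $\gamma_j$ are distinct monomials in the indeterminates
belonging to $y$. Let $K_y\subset K$ be generated over $k_1$ by all the other
indeterminates.

Since $P$ is full-dimensional, it has a vertex not containing the label $y$. In
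the corresponding basis of $L$, the coordinates of the $f_j$ are Puiseux series
with coefficients in $K_y$. The $\gamma_j$ are linearly independent over $K_y$.
So negative powers of $t$ cannot cancel in $\sum\gamma_jf_j$, and each $f_j$
lies in $L$.

Thus $L$ is generated by vectors in $F^r$, and it has a basis consisting of
such vectors. In this basis the reductions of the rescaled old vectors and of
all the $f_j$ have coordinates in $k_1$.

For a nonzero vector $f$, let $\nu(f)=\max\{a\in\bQ\mid f\in t^aL\}$. Choose
$\tau_g$ to minimize $\nu(e_{\iota_g\tau})$ over $\tau\in\cT$. If $u\in\tau_g$,
the reduction of $y_{g,u}$ is clearly defined over $k'(\Lambda_P)$.

Suppose that $u\notin\tau_g$. Then $h=\iota_g\tau_g$ is not in
$A_g\cup B_{g,u}$, so \eqref{eq:y} has the term $t^{-1}\xi_{y,h}e_h$. Since
$\nu(e_i)\ge\nu(e_h)$ for all $i\in B_{g,u}$, the first and third sums in
\eqref{eq:y} have strictly larger $\nu$ than this term. The rescaled term lies
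in $L$, so these two sums reduce to zero. After division by $s_{g,u}$, what
remains is defined over $k'(\Lambda_P)$.
\end{proof}

\subsection*{The second limit}
The generators of $\Lambda_P$ are part of a basis of $\Lambda$, so $\Lambda_P$
is saturated. Fix linear orders on the set of variables $\xi$ and on the set of
locks. Define the sign of a monomial $1\ne\lambda\in\Lambda_P$ as follows.
\begin{enumerate}
\item If $\lambda$ involves some $\xi$, take the sign of the exponent of the
first such variable.
\item Otherwise $\lambda$ involves only variables $s_{g,u}$ with $u\in\tau_g$.
Order these first by $g$ and then by the arrows, using (T1). Take the sign of
the exponent of the first variable that occurs.
\end{enumerate}
This is a lexicographic order on $\Lambda_P$. The rule depends only on
$\lambda$, and not on the cell $P$ with $\lambda\in\Lambda_P$. So condition (2)
of Lemma~\ref{lem:glue} holds, and we obtain a point $w\in\oM(r,n)(k')$.

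To evaluate a cross-ratio at $w$, choose $P$ whose cone contains its degree.
Take the limit at $t=0$, which is a point of $\bP^1(k'(\Lambda_P))$, and
specialize it. For types (a) and (c) we get $0$ by (L1). For type (b), (L2)
shows that $s_{g,u}/s_{g,u'}\in\Lambda_P$. This monomial is positive since
$u\to u'$, so we get $0$ again. Hence $w$ lies over $W_0$.

Finally, for $d\in\wP(v)$ the first limit is $\ev_v$. It is defined over $k$,
so the second limit does not change it. This proves Theorem~\ref{thm:lock}.
\qed

\section{Plane configurations}\label{sec:plane}

Put $p_1=(1,0,0)$, $p_2=(0,1,0)$, $p_3=(0,0,1)$, $p_4=(1,1,1)$. On $\oM(3,n)$,
for a label $x>4$, consider the triple
\[
M(x)=\big([x23][143][124],\ [423][1x3][124],\ [423][143][12x]\big).
\]
These are the monomials \eqref{eq:N}, so they define a morphism
$\kappa_x\colon\oM(3,n)\to\bP^2$. On a configuration whose first four vectors
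are $p_1,\dots,p_4$, the triple $M(x)$ is the vector $v_x$. For $i\le4$ put
$\kappa_i=p_i$.

\begin{lemma}\label{lem:kappa}
Let $T\to\oM(3,n)$ be a morphism, and let $f\in S_d$ vanish in the pullback of
$R_d$. Then $f(\kappa_1,\dots,\kappa_n)=0$ on $T$.
\end{lemma}

\begin{proof}
The configuration $(p_1,\dots,p_4,M(5),\dots,M(n))$ is obtained from the
generic one by a linear map and a rescaling of the first four vectors. This
gives an identity in $S$:
\[
\mu f=\pm\mu' f(p_1,\dots,p_4,M(5),\dots,M(n)),
\]
where $\mu,\mu'$ are monomials in the minors on the labels $1,\dots,4$. Locally
on $T$, write $M(x)=\kappa_x\,m_x$, where $m_x$ generates its graded piece of
$R$. Then $f(\kappa)$ annihilates $\mu'\prod_{x>4}m_x^{d_x}$. It remains to
show that this element is nonzero at each geometric point, so that it generates
its graded piece.

By (F2), the fiber $\Spec R$ contains a configuration whose polytope is
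full-dimensional and contains the barycenter of the face $\Delta(3,4)$. This
face is a simplex, so the polytope contains all its vertices. Thus the first
four vectors are in general position, and no vector is zero. Hence $\mu'$ and
all the $m_x$ are nonzero on this configuration.
\end{proof}

Now let $Z$ be an integral projective scheme over $\bZ$ with function field
$k$. Let $\Omega\subset k$ be a finite set containing $0$ and $1$. Denote the
coordinates on $(\bP^1_\bZ)^\Omega$ by $\lambda_a=(a':a'')$, $a\in\Omega$. Let
$\Sigma$ be the closed subscheme given by $\lambda_0=0$, $\lambda_1=1$, and
\begin{equation}\label{eq:sigma}
\begin{aligned}
a'b''c''+a''b'c''&=a''b''c' &&\text{whenever } a+b=c,\\
a'b'c''&=a''b''c' &&\text{whenever } ab=c,\ a\ne0.
\end{aligned}
\end{equation}
It has the tautological $k$-point $\lambda_a=a$.

\begin{lemma}\label{lem:sigma}
For a suitable $\Omega$ there is a morphism $\Sigma\to Z$ taking the
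tautological point to the generic point $\Spec k\to Z$.
\end{lemma}

\begin{proof}
Embed $Z$ in $\bP^N_\bZ$ so that no coordinate $T_i$ vanishes identically on
it, and put $a_{ij}=T_i/T_j\in k$. In each chart $T_l\ne0$, choose generators
of the ideal of $Z$. Compute each generator from $0$, $1$ and the affine
coordinates by additions, subtractions and multiplications. Let $\Omega$
consist of $0$, $1$, the $a_{ij}$, and the values in $k$ of all intermediate
results. Write $\lambda_{ij}$ for $\lambda_{a_{ij}}$.

At a point of $\Sigma$, the relation ``$\lambda_{ij}$ is finite'' is total,
because $a_{ij}a_{ji}=1$. It is transitive, because $a_{ij}a_{jl}=a_{il}$. So
$\Sigma$ is covered by the open sets $\Sigma_l$ on which all $\lambda_{il}$ are
finite. The maps $(\lambda_{0l}:\dots:\lambda_{Nl})$ on these sets glue to a
morphism $\Sigma\to\bP^N$.

On $\Sigma_l$, induction using \eqref{eq:sigma} shows that the coordinate
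attached to each intermediate result of the $l$-th chart is finite and equals
the corresponding polynomial in the $\lambda_{il}$. For a product whose first
factor has value $0$ in $k$, this follows from $\lambda_0=0$. The final results
have value $0$ in $k$. So the generators of the ideal vanish on $\Sigma_l$, and
the morphism factors through $Z$.
\end{proof}

We encode $\Sigma$ by von Staudt's method. The table below lists labelled
vectors in $k^3$, in order, following $p_1,\dots,p_4$. Different labels may
carry the same vector. An entry $(y,z)$ in the row of $x$ records the
\emph{incidence} $\det(x,y,z)=0$, with \emph{center} $z$.
\[
\begin{array}{l|l}
p_5=(1,1,0)&(p_2,p_1),\ (p_4,p_3)\\
p_6=(1,0,1)&(p_3,p_1),\ (p_4,p_2)\\
f_a=(0,a,1)&(p_3,p_2);\ \text{also }(p_3,p_1)\text{ if }a=0,\
(p_4,p_1)\text{ if }a=1\\
g_a=(1,a,1)&(p_4,p_2),\ (f_a,p_1)\\
h_a=(a,a,1)&(p_3,p_5),\ (f_a,p_1)\\
(a,c,1)\text{ for }a+b=c&(h_a,p_2),\ (f_c,p_1),\ (f_b,p_5)\\
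(a,c,1)\text{ for }ab=c,\ a\ne0&(h_a,p_2),\ (f_c,p_1),\ (g_b,p_3)
\end{array}
\]
Here $a,b,c\in\Omega$. In every incidence, $x$ and $y$ differ from $z$ as
points of $\bP^2$.

Each center has three \emph{reference points}. For $z\in\{p_1,\dots,p_4\}$ they
are the other three of these. For $z=p_5$ they are $p_1,p_3,p_6$. Any two
reference points $p,q$ have $\det(z,p,q)=\pm1$. So for each incidence we can
choose two reference points $p,q$ off the line $yz$, and we fix such a choice.

\begin{lemma}\label{lem:staudt}
Let $T$ be a scheme with a morphism $\kappa_x\colon T\to\bP^2$ for each label,
the first four being $p_1,\dots,p_4$. Suppose that
\[
\det(\kappa_z,\kappa_x,\kappa_y)\det(\kappa_z,\kappa_p,\kappa_q)=0
\]
for every incidence. Then $\kappa_{f_a}=(0:a':a'')$, and the points $(a':a'')$
define a morphism $T\to\Sigma$.
\end{lemma}

\begin{proof}
In the first two rows of the table the second factor is a unit. These rows
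force $\kappa_{p_5}=p_5$ and $\kappa_{p_6}=p_6$. Then the second factor is a
unit in all rows, so all the incidences hold on $T$. The next three rows give
\[
\kappa_{f_a}=(0:a':a''),\qquad\kappa_{g_a}=(a'':a':a''),\qquad
\kappa_{h_a}=(a':a':a''),
\]
together with $\lambda_0=0$ and $\lambda_1=1$. In the last two rows, three
lines have a common point. Their coefficient vectors are $(a'',0,-a')$,
$(0,c'',-c')$, and either $(-b'',b'',-b')$ or $(-b',b'',0)$. The vanishing of
their determinant is \eqref{eq:sigma}.
\end{proof}

It remains to turn incidences into separations. Let $C$ be a set of $r-3\ge20$
new labels, carrying the standard basis of the second summand of
$k^r=k^3\oplus k^C$.

\begin{lemma}\label{lem:lift}
Over a finitely generated purely transcendental extension of $k$, the vectors
above can be lifted from $k^3$ to $k^3\oplus k^C$ so that, for each incidence,
the lifted configuration satisfies a separation
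\[
\big(C\cup\{y,z,p,q\},\ x,\ \{p,q,e\},\ \{y,e',e''\}\big)
\quad\text{with distinct }e,e',e''\in C.
\]
\end{lemma}

\begin{proof}
Give $p_1,p_2,p_3$ all $C$-coordinates $0$, and $p_4$ all $C$-coordinates $1$.
Lift the other vectors in the order of the table. For a vector $x$ we will
prescribe three $C$-coordinates for each of its incidences. Its remaining
$C$-coordinates will be new indeterminates, and we call them \emph{free}. A
vector which occurs as $y,z,p$ or $q$ has at most two incidences, so at most
six of its coordinates are prescribed.

Consider an incidence of $x$, and put $I=C\cup\{y,z,p,q\}$. The vectors of $I$
have already been lifted, and they span. In their relation
$\sum\alpha_iv_i=0$, the coefficients $\alpha_y,\alpha_z,\alpha_p,\alpha_q$ can
be taken in $k$. We have $\alpha_y\alpha_p\alpha_q\ne0$, because $y,p,q$ lie on
three different lines through $z$.

If $\{y,z,p,q\}=\{p_1,\dots,p_4\}$, then $\alpha_e\ne0$ for all $e\in C$.
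Otherwise, the table shows that the last of these four labels is one of
$y,p,q$. Then $\alpha_e\ne0$ whenever the $e$-coordinate of this last vector is
free, since that indeterminate does not occur in the other three vectors. So
$\alpha_e\ne0$ for at least $14$ labels $e\in C$. At most six of them have been
used for other incidences of $x$. Choose three unused ones $e,e',e''$.

Since $x$ lies on the line $yz$ and differs from $z$, any lift of it has the
form
\[
\gamma_yv_y+\gamma_zv_z+\sum_{i\in C}\gamma_iv_i,\qquad\gamma_y\ne0.
\]
For $i\in C$, the choice of the $i$-coordinate of the lift gives $\gamma_i$ any
value we like. Make $\gamma_e=0$ and
$\gamma_{e'}/\alpha_{e'}=\gamma_{e''}/\alpha_{e''}=\gamma_y/\alpha_y$. By
\eqref{eq:coord}, the separation is satisfied.
\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main} (Global universality)]
Choose $\Omega$ by Lemma~\ref{lem:sigma}. Apply Theorem~\ref{thm:lock} to the
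configuration $v$ and the separations of Lemma~\ref{lem:lift}. We obtain an
open and closed subscheme $W_0\subset\oM(r,n_0)$.

For each incidence, the cross-ratio $x(pq|y)$ vanishes on $W_0$. Its numerator
is $\pm[Czxy][Czpq]$. Contract $C$ and apply Lemmas~\ref{lem:kappa},
\ref{lem:staudt} and \ref{lem:sigma}. This gives morphisms
\[
W_0\to\Sigma\to Z.
\]

Let $n\ge n_0$, and let $w\in\oM(r,n)(k')$ be given by
Theorem~\ref{thm:lock}(2). The degrees which define the morphisms $\kappa_x$
for the labels of the table lie in $\wP(v)$. In these degrees $w_d=\ev_v$. So
$w$ maps to the tautological point of $\Sigma$, and hence to the generic point
of $Z$.

Now let $\beta$ be a weight with $b_1=\dots=b_{n_0}=1$. By
\cite[\S7]{Alexeev}, $\oM_\beta(r,n)$ parametrizes stable toric varieties over
the weighted grassmannian, with polytope $\Delta(r,n)\cap\{x_i\le b_i\}$. The
face $x_{n_0+1}=\dots=x_n=0$ of this polytope is $\Delta(r,n_0)$. Restriction
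to it gives a morphism $\oM_\beta(r,n)\to\oM(r,n_0)$. The reduction morphism
$\oM(r,n)\to\oM_\beta(r,n)$ of \cite[Theorem 1.4]{Alexeev} truncates the
polytopes and leaves this face unchanged. So the image of $w$ in
$\oM_\beta(r,n)$ lies over the same point of $W_0$.

Let $W$ be the connected component of $\oM_\beta(r,n)$ containing this image.
Since $W_0$ is open and closed, $W$ maps to $W_0$, and thus to $Z$. The generic
fiber of $W\to Z$ is proper over $k$ and has a $k'$-point. As $k'$ is purely
transcendental over $k$, it has a valuation over $k$ with residue field $k$. By
the valuative criterion, the generic fiber has a $k$-point. This point extends
to a section over a dense open subset of $Z$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
(1) Take $Z=\Spec\bF_p$.

(2) Take $Z=\Spec\mathcal O_K$. The connected component of $W_\bQ$ containing
the section is a connected $K$-scheme with a $K$-point. So it is geometrically
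connected over $K$, and its components over $\overline\bQ$ are indexed by the
embeddings of $K$.

(3) Let $Z$ be an integral projective model of $X$ over the ring of integers of
a number field. Then $X$ is a connected component of $Z_\bC$. Resolve the
indeterminacy of the rational section over $X$. We obtain morphisms
$X'\to W'\to X$, where $X'$ is smooth and projective, $W'$ is a connected
component of $\oM(r,n)_\bC$, and the composite is birational. The composite
induces an isomorphism on $\pi_1$. Its pullback on integral cohomology is split
by the Gysin map. Both assertions follow.
\end{proof}

\section{Some examples}

\begin{example}
For $Z=\Spec\bF_p$ take $\Omega=\bF_p$. The relations
$1+1=2,\ \dots,\ (p-1)+1=0$ give $p=0$ on $\Sigma$. For $p=2$, the points of
the table are the seven points of the Fano plane. With all its incidences
locked, the arrangement cannot reach characteristic zero along any chain of
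deformations and degenerations in $\oM(r,n)$.
\end{example}

\begin{example}
Let $X$ be a smooth projective geometrically connected curve over $\bQ$ or
$\bF_p$. A rational section of a proper morphism to $X$ is regular. So $X$ is a
retract of a connected component of $\oM(23,n)$ over that field, for
$n\gg0$. If $X$ has positive genus, this component is not rationally chain
connected. If $X$ has no rational point, neither does the component.
\end{example}

\begin{question}
What is the least $r$ for which Theorem~\ref{thm:main} holds? Our bound comes
from the $21$ triangles of the Paley tournament. Liu's theorem \cite{Liu}
suggests that $r=5$ may already suffice.
\end{question}

\end{document}
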